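\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bD}{\mathbf D}
\newcommand{\sH}{\mathsf H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\rd}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ur}{u_{\mathrm{rad}}}

\begin{document}

\title[Soliton resolution for self-dual systems]{Soliton resolution in the critical space for self-dual Chern--Simons--Schr\"odinger systems}
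\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long time behavior of all equivariant $L^2$ solutions of the self-dual Chern--Simons--Schr\"odinger system with $N$ fields and a strictly copositive coupling matrix. This class contains the Jackiw--Pi model and the Toda reductions of the non-abelian model. At its maximal time, finite or infinite, every solution splits into radiation and a finite tower of vortices, with an error that vanishes in $L^2$. No smallness, regularity or decay is assumed, and radial data are included. The proof needs no classification or nondegeneracy of vortices. It combines a Lipschitz projection near the local solutions of the Bogomol'nyi equation with a virial identity truncated in the spectrum of the dilation generator.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the asymptotic behavior of large solutions to the \emph{self-dual Chern--Simons--Schr\"odinger system} on $\R^{1+2}$,
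\begin{equation}\label{CSS}\tag{CSS}
\left\{\begin{aligned}
\bD^j_t\phi_j&=i\bD^j_\ell \bD^j_\ell\phi_j+i\textstyle\sum_kK_{jk}|\phi_k|^2\phi_j,\\
F^j_{12}&=-\tfrac12\textstyle\sum_kK_{jk}|\phi_k|^2,\\
F^j_{01}&=-\textstyle\sum_kK_{jk}\operatorname{Im}(\overline{\phi_k}\,\bD^k_2\phi_k),\qquad
F^j_{02}=\textstyle\sum_kK_{jk}\operatorname{Im}(\overline{\phi_k}\,\bD^k_1\phi_k).
\end{aligned}\right.
\end{equation}
The unknowns are complex fields $\phi_1,\dots,\phi_N$ and real 1-forms $A^1,\dots,A^N$. We write $\bD^j=\rd+iA^j$ and $F^j=dA^j$, the index $\ell$ is summed over $1,2$, and $K$ is a real symmetric matrix. The scaling of \eqref{CSS} preserves the $L^2$ norm. Our main theorem proves the \emph{soliton resolution conjecture} for arbitrary equivariant data in this critical space; see Theorem \ref{main}.

The case $N=K=1$ is the model of Jackiw and Pi \cite{JP}. If $K$ is the Gram matrix of the simple roots of a simple Lie algebra, then \eqref{CSS} is the Toda reduction of the non-abelian model of Dunne--Jackiw--Pi--Trugenberger \cite{DJPT}. General matrices were considered in \cite{KL}.

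The mathematical work known to us concerns $N=1$. Local well-posedness above the critical regularity is studied in \cite{BDS,LST,Lim}. Oh and Pusateri \cite{OP} obtained the first result on asymptotics: small localized solutions decay and scatter, in spite of the long range gauge potential. Under equivariance, Liu and Smith \cite{LS} proved scattering in $L^2$ below the charge of the vortex, and Li and Liu \cite{LL} classified the finite energy solutions at that charge.

The closest earlier result is due to Kim, Kwon and Oh \cite{KKO1}. They proved soliton resolution for equivariant data in $H^1\cap|x|^{-1}L^2$ (in $H^1$ for finite time blow-up), and posed the problem in $H^1$ and in $L^2$ \cite[Remark 1.4]{KKO1}. In $L^2$, Dodson \cite{D2} proved weak convergence to the vortex along some sequence of times, for positive equivariance index and less than twice the charge of the vortex. For other equations we mention the resolution theorems for energy-critical waves \cite{DKM,JL}, and the recent work \cite{TZ} on the integrable Calogero--Moser equation in its critical space. We know of no earlier resolution theorem for $N\ge2$, or for radial $L^2$ data.

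There are two obstacles. First, an $L^2$ solution has neither an energy nor a pseudoconformal conservation law, and these drive the argument in \cite{KKO1}. Second, modulation theory around a soliton is not available in the usual form. For one radial field, the Hardy and Kato smoothing inequalities fail. For several fields, the solitons solve a Liouville system. They are in general not explicit, their charges may fill a hypersurface \cite{CSW}, and they may degenerate into towers of solitons at different scales. We get around these obstacles by two observations.

\begin{enumerate}
\item[1)] \emph{Only local information about solitons is needed.} On a dyadic annulus, the zero energy fields are solutions of an ODE, and they form a set on which weak and strong norms give equivalent distances. Kirszbraun's theorem then yields a Lipschitz smoothing map $u\mapsto S(u)$ that fixes all of them. This map replaces the modulation parameters.
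\item[2)] \emph{The virial identity can be truncated at the level of $L^2$.} We cut off the dilation generator, but only where it acts on $u-S(u)$. The resulting functional is bounded in terms of the charge. Its derivative is an energy, hence nonnegative, up to errors that can be absorbed.
\end{enumerate}

Bounded functions of the dilation generator were used as monotone quantities by Soffer \cite{So}, and for nonlinear equations by Liu and Soffer \cite{LSo}. Applying a virial identity to the remainder left by a soliton is an idea of Martel, Merle and Rapha\"el; see \cite{MR}. One step of our argument is an analogue of Dodson's long time Strichartz estimate \cite{D1}. Like the recent proof by Wang \cite{W} for the defocusing cubic equation, ours does not pass through a minimal counterexample.

\subsection{Statement of the main theorem}
Fix $m\in\Z^N$ and take $\phi_j=e^{im_j\theta}u_j(t,r)$ in the Coulomb gauge. Real vectors act on $\mathbb C^N$ componentwise. Set
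\[
\sigma_j[u](r)=\frac12\int_0^r|u_j|^2\,r'dr',\qquad a[u]=m-K\sigma[u],\qquad H=-\rd_r^2-\frac1r\rd_r+\frac{m^2}{r^2}.
\]
As in \cite{LS}, the system \eqref{CSS} reduces to
\begin{equation}\label{eq}
i\rd_tu=Hu+\cN(u),\qquad
\cN(u)_j=\Big(\frac{a_j^2-m_j^2}{r^2}-\sum_kK_{jk}\Big[|u_k|^2+\int_r^\infty a_k|u_k|^2\frac{dr'}{r'}\Big]\Big)u_j .
\end{equation}
This equation is locally well-posed in $L^2=L^2(r\,dr)$; see Lemma \ref{lwp}. Its Hamiltonian is
\[
E(u)=\frac12\int_0^\infty|b(u)|^2\,\frac{dr}r,\qquad b(u)=r\rd_ru-a[u]u .
\]
We write $Q_\lambda(r)=\lambda^{-1}Q(r/\lambda)$ and $\sigma(Q)=\sigma[Q](\infty)$.

\begin{definition}[Vortices and towers]
A \emph{vortex of index} $p\in\R^N$ is a nonzero $Q\in L^2$ which solves the Bogomol'nyi equation $r\rd_rQ=(p-K\sigma[Q])Q$. A \emph{tower} is a finite, possibly empty, list $(Q^1,\dots,Q^L)$ in which $Q^l$ is a vortex of index $m-K\sum_{l'<l}\sigma(Q^{l'})$.
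\end{definition}

The shift of the index records the magnetic flux of the smaller vortices. We assume that $K$ is \emph{strictly copositive}:
\begin{equation}\label{cop}
\xi\cdot K\xi>0\quad\text{for every nonzero }\xi\in[0,\infty)^N.
\end{equation}
This holds if $K$ is positive definite, and also if $K$ has nonnegative entries and a positive diagonal.

\begin{theorem}[Main Theorem]\label{main}
Assume \eqref{cop}. Let $m\in\Z^N$ and $u_0\in L^2$, and let $u$ be the solution of \eqref{eq} on its maximal interval $[0,T)$. There is $u^*\in L^2$ with the following property. Put
\[
\ur(t)=u^*,\quad\omega(t)=\sqrt{T-t}\quad\text{if }T<\infty;\qquad
\ur(t)=e^{-itH}u^*,\quad\omega(t)=\sqrt t\quad\text{if }T=\infty .
\]
Every sequence $t_n\to T$ has a subsequence for which there are a tower $(Q^1,\dots,Q^L)$ and scales $\lambda_{1,n}\ll\dots\ll\lambda_{L,n}\ll\omega(t_n)$ such that
\begin{equation}\label{res}
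\Big\Vert u(t_n)-\ur(t_n)-\sum_{l=1}^LQ^l_{\lambda_{l,n}}\Big\Vert_{L^2}\longrightarrow0 .
\end{equation}
The vector $\sigma^*=\sum_l\sigma(Q^l)$ equals $\sigma(u_0)-\sigma(u^*)$, so it does not depend on the sequence. It satisfies
\begin{equation}\label{poh}
\sigma^*\cdot K\sigma^*=2(m+1)\cdot\sigma^*,
\end{equation}
and it vanishes if and only if $T=\infty$ and $u$ scatters.
\end{theorem}

Since the sequence is arbitrary, the resolution holds continuously in time. The following two cases can be made explicit. The charge of the $j$th field is $\int_{\R^2}|\phi_j|^2dx=4\pi\sigma_j(u)$.

\begin{corollary}\label{cor}
\textup{(a)} Let $N=K=1$ and $m\in\Z$. Either $u$ scatters, or $m\ge0$ and there are $\gamma(t)\in\R$ and $\lambda(t)=o(\omega(t))$ with
\[
\nrm{u(t)-\ur(t)-e^{i\gamma(t)}Q_{\lambda(t)}}_{L^2}\to0\quad\text{as }t\to T,\qquad Q(r)=\frac{\sqrt8\,(m+1)\,r^m}{1+r^{2m+2}} .
\]
\textup{(b)} Let $K$ be half the Cartan matrix of $SU(N+1)$. Then the charge $4\pi\sigma^*_j$ which is not radiated is an integer multiple of $8\pi$, for every $j$.
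\end{corollary}

Part (a) includes the radial class $m=0$, which contains the vortex of least charge. It answers the question of \cite{KKO1} in every equivariance class.

For $N\ge2$, towers with $L\ge2$ do occur. For example, take $K=I$ and $m=(1,0)$, and pair the explicit pseudoconformal solution, of scale $T-t$, with a solution of scale $(T-t)|\log(T-t)|^{-2}$ from \cite{KKO2}.

We do not show that $L$ or the individual $Q^l$ are independent of the sequence. Equivariance and the self-dual coupling are both used in an essential way.

\subsection{Notations and conventions}
\begin{itemize}
\item We fix $M\ge1$ with $\nrm{u_0}_{L^2}\le M$. Implicit constants depend only on $N,K,m,M$.
\item $\nrm f_p$ is the norm of $L^p(r\,dr)$, and $\ip fg=\operatorname{Re}\int\bar f\cdot g\,r\,dr$.
\item We set $s=\log r$ and $\sH^j=H^j(\R,ds)$. Thus $\nrm f_{\sH^0}=\nrm{f/r}_2$ and $\nrm{rf}_{\sH^0}=\nrm f_2$. Norms on an interval of the $s$-axis are taken with respect to $ds$.
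\item $H^1_m$ consists of the $f$ with $e^{im_j\theta}f_j\in H^1(\R^2)$, and $\nrm f_{\dot H^1}^2=\nrm{\rd_sf}_{\sH^0}^2+\nrm{mf}_{\sH^0}^2$.
\item $\tau_hf(r)=f(e^hr)$ and $d_h=\tau_h-1$. The group $U_h=e^h\tau_h$ is unitary on $L^2$, with generator $\Lambda=1+\rd_s$.
\item $\rho(z)=(|z_1|^2,\dots,|z_N|^2)$, and $\nabla E(f)$ stands for $Hf+\cN(f)$.
\end{itemize}

\section{Main ideas}
The aim is to split $u=S+\eps$ so that $E(S)$ is integrable in time and $\eps$ obeys global Strichartz estimates, with bounds that depend only on the charge.

\subsubsection*{The splitting}
In the variables $z=ru$ and $\alpha=a[u]+1$, the equation $b(u)=0$ is the autonomous system
\begin{equation}\label{ode}
\rd_sz=\alpha z,\qquad\rd_s\alpha=-\tfrac12K\rho(z).
\end{equation}
We measure the distance from $u$ to the solutions of \eqref{ode} on each interval of length four in $s$. A weighted sum of these distances gives a \emph{defect} $\delta(u)$. The map $S$ is also built interval by interval. Since it is Lipschitz from a weak norm to a strong one, $\rd_tS$ is bounded in a strong norm by the defect. Since it is local, it does not see how the vortices are arranged across scales.

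\subsubsection*{The truncated virial identity}
Formally, $\frac d{dt}\frac12\ip{iu}{\Lambda u}=2E(u)$. On $\eps$ we replace $\Lambda$ by an average of the difference quotients $(U_h-U_{-h})/(2\sinh h)$ over $|h|\le1/R$. The trapezoid rule shows that the main nonlinear error is $|h|^{-1}\nrm{d_h\eps}_6^3$. A Strichartz estimate bounds its time integral by the quantity we want to control, but with no gain. This borderline bound still shows that $\eps$ has one derivative on average. The pigeonhole principle then gives a value of $R$ for which the error is small.

\subsubsection*{Asymptotics}
The spacetime bound implies that $\eps$ scatters. It also shows that $S$ is frozen for $r\gtrsim\omega(t)$ and almost solves \eqref{ode} for $r\les\omega(t)$. The Pohozaev identity and \eqref{cop} then split $S$ into finitely many vortices, with no charge left between them.

\subsection*{Structure of the paper}
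Section \ref{s:red} states four propositions and deduces Theorem \ref{main} from them. The splitting is constructed in Section \ref{s:split}, the spacetime bound is proved in Section \ref{s:bound}, and the asymptotic analysis is carried out in Section \ref{s:asy}.

\section{Reduction of the main theorem}\label{s:red}
The first three propositions hold for every real symmetric $K$.

\begin{proposition}[Splitting]\label{p:split}
On the ball $\nrm u_2\le2M+1$ there are a map $u\mapsto S=S(u)$ and a lower semicontinuous function $\delta(u)\in[0,\infty]$ such that, with $\eps=u-S$:
\begin{enumerate}
\item[(a)] $S(0)=0$, $\nrm S_4\les\nrm u_4$, and $\nrm{r^j(S(u)-S(\tilde u))}_{\sH^4}\les\nrm{r^j(u-\tilde u)}_{\sH^{-2}}$ for $j=1,2$;
\item[(b)] $\nrm{\eps/r}_2+\nrm{b(S)}_{\sH^3}+\nrm{r^2\nabla E(S)}_{\sH^2}\les\delta(u)$;
\item[(c)] $\delta(u)\les E(f)^{1/2}+\nrm{(u-f)/r}_2$ whenever $\nrm f_2\le2M+1$.
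\end{enumerate}
\end{proposition}

For a solution $u$ we define
\[
k(t)=\delta(u(t))^2+\nrm{\eps(t)}_4^4 .
\]
The second proposition is the heart of the paper. Its constant is the same for all solutions with $\nrm{u_0}_2\le M$.

\begin{proposition}[Spacetime bound]\label{p:bound}
We have $\int_0^Tk(t)\,dt\les1$.
\end{proposition}

The third proposition extracts the radiation.

\begin{proposition}[Asymptotic self-duality]\label{p:asy}
There are $u^*\in L^2$ and functions $f(t)$, bounded in $L^2$, such that for every $\eta>0$, as $t\to T$,
\[
\nrm{u(t)-\ur(t)-f(t)}_2+\nrm{\ur(t)}_{L^2(r\le\omega(t))}+\nrm{f(t)}_{L^2(r\ge\eta\omega(t))}+\nrm{b(f(t))}_2\longrightarrow0 .
\]
\end{proposition}

The last one does not involve time.

\begin{proposition}[Towers]\label{p:tower}
Assume \eqref{cop}. Let $f_n$ be bounded in $L^2$, with $\nrm{b(f_n)}_2\to0$. Along a subsequence, $\nrm{f_n-\sum_lQ^l_{\lambda_{l,n}}}_2\to0$ for some tower and some scales $\lambda_{1,n}\ll\dots\ll\lambda_{L,n}$. The vector $\sum_l\sigma(Q^l)$ satisfies \eqref{poh}.
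\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{p:tower} to the functions $f(t_n)$ of Proposition \ref{p:asy}. This gives \eqref{res} and \eqref{poh}. We have $\lambda_{L,n}\ll\omega(t_n)$ because $f(t)$ vanishes in the limit on $r\ge\eta\omega(t)$ for every $\eta$. The components of $f(t)$ and $\ur(t)$ are asymptotically orthogonal, so conservation of each charge gives $\sigma^*=\sigma(u_0)-\sigma(u^*)$.

If $\sigma^*=0$, then $u(t)-\ur(t)\to0$. For $T=\infty$ this is scattering. For $T<\infty$ it would allow us to continue $u$ beyond $T$, which is impossible. Conversely, a scattering solution leaves no charge in $r\le\sqrt t$, so $\sigma^*=0$.
\end{proof}

\section{The splitting}\label{s:split}
We begin with the multilinear estimates used throughout the paper. We then study \eqref{ode} and prove Proposition \ref{p:split}.

\subsection{Multilinear estimates and local theory}
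For $u\in H^1_m$, an integration by parts gives $E(u)=\frac12\nrm u_{\dot H^1}^2+\cP(u)$, where
\[
\cP(u)=\sum_j\int\Big(\frac{a_j^2-m_j^2}{2r^2}-\frac14\sum_kK_{jk}|u_k|^2\Big)|u_j|^2\,r\,dr,\qquad \cN=\nabla\cP .
\]
Let $\cA f=r^{-2}\int_0^rf\,r'dr'$ and $f^\sharp=|f|+(\cA|f|^2)^{1/2}$. By the inequalities of Hardy and H\"older,
\[
\nrm{\cA f}_p\les\nrm f_p\quad(p>1),\qquad r^{2/p}|\cA f|\les\nrm f_p\quad(p\ge1).
\]
Hence $\nrm{f^\sharp}_p\les\nrm f_p$ for $p>2$. By Fubini's theorem, $\nrm{f^\sharp/r}_2\les\nrm{f/r}_2$. The functional $\cP$ is a finite sum of real multilinear forms, each bounded by a multiple of
\[
\cM_4=\int\big(|f_1||f_2|+\cA(|f_1||f_2|)\big)|f_3||f_4|\,r\,dr
\quad\text{or}\quad
\cM_6=\int r^2\cA(|f_1||f_2|)\,\cA(|f_3||f_4|)\,|f_5||f_6|\,r\,dr .
\]

\begin{lemma}\label{multi}
Let $\cM$ be $\cM_4$ or $\cM_6$.
\begin{enumerate}
\item[(i)] If one argument is $\psi$, another is $e$, and the rest are bounded pointwise by a function $g$ with $\nrm g_2\les1$, then $\cM\les\int\psi^\sharp e^\sharp(g^\sharp)^2\,r\,dr$.
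\item[(ii)] If three arguments are $\psi$ and the rest are $O(1)$ in $L^2$, then $\cM\les\nrm\psi_6^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By Cauchy--Schwarz, $\cM_4\le\int f_1^\sharp f_2^\sharp f_3^\sharp f_4^\sharp\,r\,dr$. In $\cM_6$, at least two of $f_1,\dots,f_4$ are not the distinguished arguments. We remove them with the bound $r(\cA|f|^2)^{1/2}\le\nrm f_2$ and argue in the same way.

(ii) The products $G_1=|f_1||f_2|$, $G_2=|f_3||f_4|$, $G_3=|f_5||f_6|$ lie in $L^1$, $L^{3/2}$ or $L^3$, according as they contain zero, one or two copies of $\psi$. For $\cM_4$ we use the inequalities of H\"older and Hardy. For $\cM_6$ there are three cases.

If $G_1$ or $G_2$ contains no $\psi$, the bound $r^2\cA G\le\nrm G_1$ reduces the claim to $\cM_4$. If $G_3$ contains no $\psi$, we use the pointwise bounds on $\cA G_1$ and $\cA G_2$ with exponents $3$ and $3/2$. If each product contains one $\psi$, we use $r^2\cA G_1\,\cA G_2\les\nrm{G_1}_{3/2}\nrm{G_2}_{3/2}^{1/2}(\cA G_2)^{1/2}$, and place the last factor in $L^3$.
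\end{proof}

\begin{lemma}[Local theory]\label{lwp}
For $u_0\in L^2$ there is a unique maximal solution $u\in C([0,T);L^2)$ of \eqref{eq} which is in $L^4_tL^4$ on compact intervals. Each $\nrm{u_j}_2$ is conserved. On each compact interval, nearby data give solutions which depend on them in a Lipschitz way in $L^\infty_tL^2\cap L^4_tL^4$. If $u_0\in C_c^\infty(0,\infty)$, then $u\in L^\infty_tH^1_m$ and $\rd_tu\in L^\infty_tL^2$ on compact intervals.
\end{lemma}
We call a solution with the last two properties \emph{regular}.
\begin{proof}
By Lemma \ref{multi}(i), on bounded subsets of $L^2$ we have
\[
\nrm{\cN(u)-\cN(\tilde u)}_{4/3}\les(\nrm u_4+\nrm{\tilde u}_4)^2\nrm{u-\tilde u}_4 .
\]
All statements but the last follow by the usual contraction argument with the $L^4$ Strichartz estimate, as in \cite[\S2]{LS}. The charges are conserved because the potentials in \eqref{eq} are real.

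If $u_0\in C_c^\infty(0,\infty)$, then $\nabla E(u_0)\in L^2$, and the same estimates applied to $u-u_0$ give $\nrm{u(h)-u_0}_2=O(h)$. Comparing $u(\cdot+h)$ with $u$, we get $\rd_tu\in L^\infty_tL^2\cap L^4_tL^4$. Hence $u\in L^\infty_tL^4$, and $Hu=i\rd_tu-\cN(u)$ is bounded in $L^2+L^{4/3}\subset H^{-1}(\R^2)$. Thus $u\in L^\infty_tH^1_m$.
\end{proof}

\subsection{Local solutions of the Bogomol'nyi equation}
Let $V_\ell=(\ell-1,\ell+1)$ and $W_\ell=(\ell-2,\ell+2)$ for $\ell\in\Z$. If $\nrm f_2\le2M+1$, the pair $(rf,a[f]+1)$ solves \eqref{ode} with the error $r\,b(f)$ in the first equation, and $a[f]$ is bounded. By Sobolev embedding there is $C_0=C_0(N,K,m,M)$ such that $|a[f]+1|\le C_0$ everywhere, and such that $|rf|+|a[f]+1|\le C_0$ on $W_\ell$ whenever $\nrm{r\,b(f)}_{L^2(W_\ell)}\le1$.

Let $\cZ(W)$ be the set of solutions $(z,\alpha)$ of \eqref{ode} on the interval $W$ with $|z|+|\alpha|\le C_0+1$. Define
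\[
\delta_\ell(u)=\inf_{(z,\alpha)\in\cZ(W_\ell)}\Big(\nrm{ru-z}_{L^2(W_\ell)}+\nrm{a[u]+1-\alpha}_{L^\infty(W_\ell)}\Big),\qquad
\delta(u)^2=\sum_{\ell\in\Z}e^{-2\ell}\delta_\ell(u)^2 .
\]

\begin{lemma}\label{local}
\textup{(i)} If $(z,\alpha),(\tilde z,\tilde\alpha)\in\cZ(V_\ell)$, then $\nrm{z-\tilde z}_{H^4(V_\ell)}\les\nrm{z-\tilde z}_{H^{-2}(V_\ell)}$.

\textup{(ii)} If $\nrm f_2\le2M+1$, then $\delta_\ell(f)\les\nrm{r\,b(f)}_{L^2(W_\ell)}$.
\end{lemma}
\begin{proof}
(i) Put $\zeta=z-\tilde z$ and $\eta=(\alpha-\tilde\alpha)\tilde z$. Then
\[
\rd_s\zeta=\alpha\zeta+\eta,\qquad\rd_s\eta=\tilde\alpha\eta-\tfrac12\big(K(\rho(z)-\rho(\tilde z))\big)\tilde z,
\]
and $|z_j|^2-|\tilde z_j|^2=\operatorname{Re}\big(\overline{(z_j+\tilde z_j)}\,\zeta_j\big)$. This is a real linear system for $(\zeta,\eta)$, whose coefficients are bounded together with their derivatives. Therefore
\[
\nrm\zeta_{H^4}\les\nrm\zeta_{L^2}+\nrm\eta_{L^2}\les\nrm\zeta_{H^1}.
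\]
For every $c>0$ we have $\nrm\zeta_{H^1}\le c\nrm\zeta_{H^4}+C_c\nrm\zeta_{H^{-2}}$. Taking $c$ small proves (i).

(ii) Let $\beta=\nrm{r\,b(f)}_{L^2(W_\ell)}$. If $\beta$ is below a small constant, solve \eqref{ode} with the value of $(rf,a[f]+1)$ at $s=\ell$. By Gr\"onwall's inequality the solution exists on $W_\ell$ and stays within $O(\beta)$ of that pair, so it belongs to $\cZ(W_\ell)$. Otherwise, the constant solution with $z=0$ and the same value of $\alpha$ at $s=\ell$ gives $\delta_\ell(f)\les1\les\beta$.
\end{proof}

\subsection{Proof of Proposition \ref{p:split}}
Kirszbraun's theorem \cite[Chapter 1]{BL} states that a Lipschitz map from a subset of a Hilbert space into a Hilbert space extends to the whole space with the same constant. By Lemma \ref{local}(i), there are uniformly Lipschitz maps
\[
\mathcal R_\ell:H^{-2}(V_\ell)\to H^4(V_\ell)\quad\text{with}\quad\mathcal R_\ell z=z\ \text{ for all }(z,\alpha)\in\cZ(V_\ell).
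\]
In particular $\mathcal R_\ell0=0$. Choose $\vartheta\in C_c^\infty(-1,1)$ with $\sum_\ell\vartheta(s-\ell)=1$, and define $S=S(u)$ by
\[
rS=\sum_{\ell\in\Z}\vartheta(s-\ell)\,\mathcal R_\ell\big(ru|_{V_\ell}\big).
\]

\emph{Proof of \textup{(a)}.} We have $\nrm{r(S(u)-S(\tilde u))}_{H^4(V_\ell)}\les\nrm{r(u-\tilde u)}_{H^{-2}(W_\ell)}$. Multiply by $e^{(j-1)\ell}$, square and sum. With $\tilde u=0$ we also get $\nrm{rS}_{L^4(V_\ell)}\les\nrm{ru}_{L^4(W_\ell)}$, which gives $\nrm S_4\les\nrm u_4$.

\emph{Proof of \textup{(c)}.} By Cauchy--Schwarz, $|\delta_\ell(u)-\delta_\ell(f)|\les\nrm{u-f}_{L^2(r\le e^{\ell+2})}$. This shows that $\delta$ is lower semicontinuous. Combined with Lemma \ref{local}(ii) and
\begin{equation}\label{sum}
\sum_\ell e^{-2\ell}\nrm g_{L^2(r\le e^{\ell+2})}^2\les\nrm{g/r}_2^2,
\end{equation}
it also gives (c).

\emph{Proof of \textup{(b)}.} The set $\cZ(W_\ell)$ is compact, so we can choose $(z,\alpha)$ attaining $\delta_\ell=\delta_\ell(u)$. The maps $\mathcal R_{\ell-1},\mathcal R_\ell,\mathcal R_{\ell+1}$ fix the restrictions of $z$. Hence
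\[
\nrm{rS-z}_{H^4(V_\ell)}+\nrm{r\eps}_{L^2(V_\ell)}\les\delta_\ell ,
\]
and so $\nrm{\eps/r}_2\les\delta(u)$. Next,
\[
r\,b(S)=(\rd_s-a[S]-1)(rS-z)-(a[S]+1-\alpha)z .
\]
On $V_\ell$ the function $a[S]+1-\alpha$ is bounded by $C\delta_\ell+C\nrm\eps_{L^2(r\le e^{\ell+2})}$. Its derivative is $-\frac12K(\rho(rS)-\rho(z))$, which is $O(\delta_\ell)$ in $H^3(V_\ell)$. By \eqref{sum}, $\nrm{b(S)}_{\sH^3}\les\delta(u)$.

Finally, write $b=b(S)$. Since $\int_s^\infty\operatorname{Re}(\bar b_kS_k)\,ds'=-\frac12|S_k|^2-\int_s^\infty a_k|S_k|^2ds'$, we have the pointwise identity
\[
r^2\nabla E(S)_j=-(\rd_s+a_j)b_j+rS_j\sum_kK_{jk}\int_s^\infty e^{s-s'}\operatorname{Re}\big(\bar b_k\,r'S_k\big)\,ds' .
\]
By (a), $\nrm{rS}_{\sH^4}\les1$. Young's inequality then gives $\nrm{r^2\nabla E(S)}_{\sH^2}\les\nrm b_{\sH^3}$. \qed

\section{The spacetime bound}\label{s:bound}
We first derive Strichartz estimates for $\eps$, then the truncated virial identity, and then Proposition \ref{p:bound}.

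Let $\bar S(r)=\sup_{|h|\le1}\sum_{j\le2}|\rd_s^jS(e^hr)|$. Since $\nrm{rS}_{\sH^4}\les1$, we have $\nrm{\bar S}_2\les1$ and $\bar S^\sharp\les1/r$. Suppose that one argument of $\cM$ is $\psi$, another is bounded by $e$, and the rest are bounded by $e+\bar S$, where $\nrm e_2\les1$. Then Lemma \ref{multi}(i) gives
\begin{equation}\label{basic}
\cM\les\int\psi^\sharp\big((e^\sharp)^3+r^{-2}e^\sharp\big)\,r\,dr\les\nrm\psi_4\nrm e_4^3+\nrm{\psi/r}_2\nrm{e/r}_2 .
\end{equation}

\subsection{Estimates for the remainder}
Let $H_1=r^{-2}(-\rd_s^2+1)$, acting on each component. For $\psi=e^{-itH_1}\psi_0$ we have
\begin{equation}\label{lin}
\nrm\psi_{L^4_tL^4}+\nrm{\psi/r}_{L^2_tL^2}+\nrm{r^{1/2}\psi}_{L^4_tL^\infty}\les\nrm{\psi_0}_2 .
\end{equation}
The first bound is the Strichartz estimate for $e^{i\theta}\psi$. The second follows from the Hankel transform, Plancherel's theorem in $t$, and $\int_0^\infty J_1(y)^2dy/y<\infty$. For the third (compare \cite{KTV}), the kernel of $e^{-itH_1}$ has modulus $C|t|^{-1}|J_1(rr'/2t)|\les|t\,rr'|^{-1/2}$, and the usual $TT^*$ argument applies.

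\begin{lemma}\label{rem}
Let $u$ be a solution, and let $I=[t_1,t_2]\subset[0,T)$ satisfy $\int_Ik<\infty$. Then
\begin{gather}
\nrm{r^2\rd_tS}_{\sH^4}\les k^{1/2}\quad\text{a.e. on }I,\label{St}\\
\nrm{e^{it_2H_1}\eps(t_2)-e^{it_1H_1}\eps(t_1)}_2\les\big(\textstyle\int_Ik\big)^{1/2}+\big(\textstyle\int_Ik\big)^{3/4},\label{cauchy}\\
\int_I\nrm{r^{1/2}\eps}_\infty^4\,dt\les1+\int_Ik\,dt.\label{str}
\end{gather}
\end{lemma}
\begin{proof}
Put $F=\cN(u)-\cN(S)$, so that $i\rd_tu=\nabla E(S)+H\eps+F$ on $r>0$. Every term of $\ip F\psi$ has an argument $\psi$ and an argument $\eps$. By \eqref{basic},
\begin{equation}\label{F}
|\ip F\psi|\les k^{3/4}\nrm\psi_4+k^{1/2}\nrm{\psi/r}_2 .
\end{equation}
The middle expression in \eqref{basic} is also bounded by $\nrm\psi_\infty\nrm\eps_3^3+k^{1/2}\nrm{\psi/r}_2$, and $\nrm\eps_3^3\le\nrm\eps_2\nrm\eps_4^2$. Hence $\nrm{r^2F}_{\sH^{-1}}\les k^{1/2}$. With Proposition \ref{p:split}(b) this gives $\nrm{r^2\rd_tu}_{\sH^{-2}}\les k^{1/2}$. By Proposition \ref{p:split}(a), $r^2(S(t)-S(t_1))$ is absolutely continuous in $\sH^4$, and \eqref{St} holds.

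On $r>0$ we now have
\[
i\rd_t\eps=H_1\eps+G,\qquad G=(m^2-1)r^{-2}\eps+\nabla E(S)-i\rd_tS+F,
\]
and $G$ obeys \eqref{F} as well. We test this equation with $\psi=e^{-itH_1}\psi_0$, where $e^{i\theta}\psi_0$ is a Schwartz function. Since $|\psi|+r|\rd_r\psi|=O(r)$, cutting $\psi$ off at $r\sim r_0$ produces commutator terms of size $O(r_0\nrm{\eps/r}_2)$. These vanish as $r_0\to0$, so Duhamel's formula holds. Together with \eqref{lin} it gives \eqref{cauchy}.

Divide $I$ into at most $1+\int_Ik$ intervals on which $\int k\le1$. On each of them, \eqref{F} and duality give $G=G_1+G_2$ with $\nrm{rG_1}_{L^2_tL^2}+\nrm{G_2}_{L^{4/3}_tL^{4/3}}\les1$. The Christ--Kiselev lemma \cite{CK} says that an integral operator bounded from $L^p_t$ to $L^q_t$, with $p<q$, remains bounded when it is truncated to earlier times. With \eqref{lin}, it gives $\nrm{r^{1/2}\eps}_{L^4_tL^\infty}\les1$ on each interval. Summing the fourth powers gives \eqref{str}.
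\end{proof}

\subsection{The truncated virial identity}
Fix an even function $0\le\varphi\in C_c^\infty(-\frac12,\frac12)$ with $\int\varphi=1$. For $R\ge2$ let $\varphi_R=R\varphi(R\,\cdot)$ and $\kappa_R=\varphi_R*\varphi_R$, and set
\[
P_R=\int\varphi_R(h)\tau_h\,dh,\qquad\Lambda_h=\frac{U_h-U_{-h}}{2\sinh h},\qquad\Lambda^R=\lim_{\eta\to0}\int_{|h|>\eta}\kappa_R(h)\Lambda_h\,dh,\qquad B=\Lambda-\Lambda^R .
\]
After conjugation by a power of $r$, the operator $\Lambda^R$ is a convolution in $s$. It is a truncated Hilbert transform times $O(R)$, plus a kernel of $L^1$ norm $O(R)$. So the limit exists strongly, with norm $O(R)$, on $L^2$, $L^4$, $\sH^0$ and $H^1_m$. Moreover $\Lambda^R$ is skew-adjoint on $L^2$. Taylor's formula gives
\begin{equation}\label{B}
\nrm{rBf}_2\les R^{-1}\nrm{r^2f}_{\sH^2},\qquad|BS|\les R^{-1}\bar S .
\end{equation}
The $\dot H^1$ inner product is invariant under $\tau_h$. Hence $\ip{Hf}{\Lambda_hf}=\ip f{\tau_hf}_{\dot H^1}$, and
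\begin{equation}\label{kin}
\ip{Hf}{\Lambda^Rf}=\nrm{P_Rf}_{\dot H^1}^2\qquad(f\in H^1_m).
\end{equation}
Our virial functional is
\[
\cG=\tfrac12\ip{iu}{\Lambda^Ru}+\ip{iu}{BS}-\tfrac12\ip{iS}{BS},\qquad|\cG|\les R .
\]
Formally it equals $\frac12\ip{iu}{\Lambda u}-\frac12\ip{i\eps}{B\eps}$. We also set
\[
\gamma_h=k^{1/2}\nrm{d_h\eps/r}_2+k^{3/4}\nrm{d_h\eps}_4 .
\]

\begin{lemma}\label{vir}
For a regular solution, $k$ and $\nrm\eps_{\sH^1}$ are locally bounded in time, and for a.e.\ $t$,
\begin{gather}
\big|\cG'-2E(S+P_R\eps)\big|\les\frac kR+R\int_{|h|\le1/R}\Big(\gamma_h+\frac{\nrm{d_h\eps}_6^3}{|h|}\Big)\,dh,\label{vir1}\\
\big|2E(S+P_R\eps)-\nrm{P_R\eps}_{\dot H^1}^2\big|\les k .\label{vir2}
\end{gather}
\end{lemma}
\begin{proof}
\emph{Step 1: regularity.} By Proposition \ref{p:split}(a), and (c) with $f=u$, the function $k$ is locally bounded. So $\eps$, $mS=mu-m\eps$, $b(S)$ and $\rd_sb(S)$ are in $\sH^0$. We have $|a[S]-m|\les r\nrm S_4^2$ and $|\rd_sa[S]|\les r^2|S|^2\les r|S|$. Therefore the relation $\rd_sS=b(S)+a[S]S$ shows that $S,\Lambda S\in H^1_m$ and $\eps\in\sH^1$, locally uniformly in $t$. By Proposition \ref{p:split}(a), $rS$ is locally Lipschitz in $t$ with values in $\sH^4$. We may thus differentiate:
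\[
\cG'=\ip{\nabla E(u)}{\Lambda S+\Lambda^R\eps}+\ip{i\eps}{B\rd_tS}.
\]
The last term is $O(k/R)$ by \eqref{St} and \eqref{B}.

\emph{Step 2: expansion.} Write
\[
E(S+\eps)=E(S)+\ip{\nabla E(S)}\eps+\tfrac12\nrm\eps_{\dot H^1}^2+\cU(S,\eps).
\]
Here $\cU$ is the sum of the terms of $\cP(S+\eps)$ with at least two arguments $\eps$. This expansion with $P_R\eps$ in place of $\eps$, together with \eqref{basic} and Proposition \ref{p:split}(b), gives \eqref{vir2}.

The main term of $\cG'$ is the derivative of the above expression in the direction $(\Lambda S,\Lambda^R\eps)$. By scaling, $E(U_hS)=e^{2h}E(S)$ and $\nabla E(U_hS)=e^{2h}U_h\nabla E(S)$. Using also \eqref{kin}, we find that this derivative equals
\[
2E(S)+2\ip{\nabla E(S)}\eps+\ip{B\nabla E(S)}\eps+\nrm{P_R\eps}_{\dot H^1}^2+D\cU[\Lambda S,\Lambda^R\eps].
\]
By \eqref{B} and \eqref{basic}, both $\ip{B\nabla E(S)}\eps$ and $D\cU[BS,0]$ are $O(k/R)$. Since $1-P_R=-\int\varphi_Rd_h\,dh$, we also have
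\[
|\ip{\nabla E(S)}{(1-P_R)\eps}|+|\cU(S,\eps)-\cU(S,P_R\eps)|\les\int\varphi_R(h)\gamma_h\,dh .
\]
Put $x=(S,\eps)$. To prove \eqref{vir1}, it now suffices to show that for $0<|h|\le\frac12$,
\begin{equation}\label{trap}
|D\cU(x)[\Lambda_hx]-2\cU(x)|\les|h|k+\gamma_h+|h|^{-1}\nrm{d_h\eps}_6^3 .
\end{equation}

\emph{Step 3: the trapezoid rule.} Let $p(y)=\cU(x+y(U_h-1)x)$ for $0\le y\le1$. Since $\cU\circ U_h=e^{2h}\cU$,
\[
p(1)=e^{2h}p(0),\qquad p'(0)=D\cU(x)[(U_h-1)x],\qquad p'(1)=e^{2h}D\cU(x)[(1-U_{-h})x].
\]
The trapezoid rule says that $p'(0)+p'(1)=2(p(1)-p(0))+O(\sup|p'''|)$. Consequently
\[
D\cU(x)[\Lambda_hx]=\frac{p'(0)+e^{-2h}p'(1)}{2\sinh h}=2e^h\,\cU(x)+O\big(|p'(1)|+|h|^{-1}\sup|p'''|\big).
\]

Let $e=|\eps|+|\tau_h\eps|$, so that $\nrm e_4^4+\nrm{e/r}_2^2\les k$. Along the segment, the two components of the argument of $\cU$ are $O(\bar S)$ and $O(e)$. The increments are
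\[
(U_h-1)S=O(|h|\bar S),\qquad(U_h-1)\eps=d_h\eps+O(|h|e).
\]
Every term of $\cU$ contains the second component at least twice. Thus \eqref{basic} gives $|p|\les k$ and $|p'|\les|h|k+\gamma_h$.

Each term of $p'''$ has three increments. If all three are $d_h\eps$, we use Lemma \ref{multi}(ii). If one or two are $d_h\eps$, there is a factor $|h|$, and we use \eqref{basic} with $\psi=d_h\eps$. Otherwise there is a factor $|h|^3$. Hence
\[
|p'''|\les\nrm{d_h\eps}_6^3+|h|\gamma_h+|h|^3k,
\]
and \eqref{trap} follows.
\end{proof}

\subsection{Proof of Proposition \ref{p:bound}}
The quantity $k$ is a lower semicontinuous function of $u\in L^2$. By Lemma \ref{lwp} and Fatou's lemma, it suffices to consider a regular solution on a compact interval $I$. Set
\[
X=1+\int_Ik\,dt,\qquad D(h)=\int_I\nrm{d_h\eps/r}_2^2\,dt,\qquad d\nu(\xi)=\Big(\int_I(1+\xi^2)|\hat\eps(t,\xi)|^2dt\Big)d\xi,
\]
where $\hat\eps$ is the Fourier transform in $s$. Both $X$ and the measure $\nu$ are finite. We must show that $X\les1$.

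H\"older's inequality gives
\begin{equation}\label{hold}
\nrm f_6^3\le\nrm{r^{1/2}f}_\infty^2\nrm{f/r}_2,\qquad\nrm f_4^4\le\nrm f_2\nrm f_6^3 .
\end{equation}
Using \eqref{str} and $D(h)\les X$, we obtain for $|h|\le\frac12$
\begin{equation}\label{gain}
\int_I\nrm{d_h\eps}_6^3\les(XD(h))^{1/2},\qquad\int_I\gamma_h\les X^{7/8}D(h)^{1/8},\qquad\int_I\nrm\eps_4^4\les\Big(X\int_I\delta(u)^2\Big)^{1/2}.
\end{equation}

\emph{Step 1: one derivative on average.} We claim that
\begin{equation}\label{avg}
\nu([-R,R])\les R+X\quad(R\ge2),\qquad D(h)\les|h|+Xh^2\quad(|h|\le\tfrac12).
\end{equation}
Let $\Theta=\sup_{R\ge2}\nu([-R,R])/(R+X)$, which is finite. By Plancherel's theorem and a dyadic sum,
\[
D(h)\les\int\min(h^2,\xi^{-2})\,d\nu\les\Theta(|h|+Xh^2).
\]
We have $\hat\varphi\ge\cos\frac12$ on $[-1,1]$. Integrating Lemma \ref{vir} over $I$ and using \eqref{gain}, we therefore get
\[
\nu([-R,R])\les X+\int_I\nrm{P_R\eps}_{\dot H^1}^2\les R+X+R\int_{|h|\le1/R}\frac{(XD(h))^{1/2}}{|h|}\,dh\les(1+\Theta^{1/2})(R+X).
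\]
Thus $\Theta\les1+\Theta^{1/2}$, which proves \eqref{avg}.

\emph{Step 2: a good value of $R$.} Let $\Gamma$ be a large integer, and suppose that
\begin{equation}\label{big}
X\ge\Gamma^{4\Gamma^2+4}.
\end{equation}
Implicit constants will not depend on $\Gamma$. Since $\nu([-X,X])\les X$, there is $1\le j\le\Gamma^2$ with
\begin{equation}\label{gap}
\nu\big(\Gamma^{4j}<|\xi|\le\Gamma^{4j+4}\big)\les\Gamma^{-2}X .
\end{equation}
Take $R'=\Gamma^{4j+1}$ and $R=\Gamma^{4j+2}$, so that $\Gamma^6\le R\le\Gamma^{-2}X$. We estimate the integral over $I$ of the right side of \eqref{vir1}.

By \eqref{avg}, $D(h)\les X|h|$. So the terms $k/R$ and $\gamma_h$ contribute $O(R^{-1/8}X)$. In the remaining term, the range $|h|\le(\Gamma R)^{-1}$ contributes at most a multiple of
\[
R\int_0^{1/(\Gamma R)}\big(X^{1/2}h^{-1/2}+X\big)\,dh\les\Gamma^{-1}X .
\]

Now let $(\Gamma R)^{-1}\le|h|\le R^{-1}$, so that $D(h)\les Xh^2$. Split $\eps=P_{R'}\eps+(1-P_{R'})\eps$. The kernel of $d_hP_{R'}$ is supported in $[-1,1]$ and has $L^1$ norm $O(|h|R')=O(\Gamma^{-1})$. By \eqref{hold} and \eqref{str},
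\[
\int_I\nrm{d_hP_{R'}\eps}_6^3\les\Gamma^{-2}(XD(h))^{1/2}\les\Gamma^{-2}|h|X .
\]
For the other piece,
\[
\int_I\nrm{d_h(1-P_{R'})\eps}_{\sH^0}^2\les\int\min\big(1,(\xi/R')^2\big)\min(h^2,\xi^{-2})\,d\nu\les\Gamma^{-2}h^2X .
\]
Indeed, for $|\xi|\le\Gamma^{4j}$ the first factor is at most $\Gamma^{-2}$. The middle range is covered by \eqref{gap}. By \eqref{avg}, the range $|\xi|>\Gamma^2R$ contributes $O((\Gamma^2R)^{-2}X)$, and $(\Gamma^2R)^{-2}\le\Gamma^{-2}h^2$. Using \eqref{hold} and \eqref{str} again, we get
\[
\int_I\nrm{d_h(1-P_{R'})\eps}_6^3\les\Gamma^{-1}|h|X.
\]
Since $|\cG|\les R$, we conclude from \eqref{vir1} that
\begin{equation}\label{smallE}
\int_IE(S+P_R\eps)\,dt\les\Gamma^{-1/2}X .
\end{equation}

\emph{Step 3: conclusion.} Let $f=S+P_R\eps=P_Ru+(1-P_R)S$. Then $\nrm f_2\le2M+O(1/R)\le2M+1$ for large $\Gamma$, and $u-f=(1-P_R)\eps$. Proposition \ref{p:split}(c) and \eqref{smallE} give
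\[
\int_I\delta(u)^2\les\Gamma^{-1/2}X+\sup_{|h|\le1/R}D(h)\les\Gamma^{-1/2}X .
\]
By the last bound in \eqref{gain}, $X\le1+C\Gamma^{-1/4}X$. This contradicts \eqref{big} when $\Gamma$ is a sufficiently large constant. Hence $X\les1$. \qed

\section{Asymptotic analysis}\label{s:asy}
We now prove Propositions \ref{p:asy} and \ref{p:tower}, and then Corollary \ref{cor}.

\subsection{Proof of Proposition \ref{p:asy}}
By Proposition \ref{p:bound} and \eqref{cauchy}, $e^{itH_1}\eps(t)$ converges in $L^2$ as $t\to T$. By \eqref{St},
\begin{equation}\label{slow}
\nrm{r(S(t)-S(t'))}_2\les(t-t')^{1/2}\Big(\int_{t'}^Tk\Big)^{1/2}\qquad(t'<t).
\end{equation}

\emph{Step 1: the radiation.} Suppose that $T<\infty$. Then $\eps(t)$ converges in $L^2$ to some $\eps^*$. By \eqref{slow} and Fatou's lemma, there is $S^*\in L^2$ with $\nrm{r(S(t)-S^*)}_2=o(\omega(t))$. We set $u^*=\eps^*+S^*$.

Suppose that $T=\infty$, and put $S^*=0$. In each equivariance class, the free evolution of $\psi_0$ equals $t^{-1}e^{ir^2/4t}(\mathcal W\psi_0)(r/t)+o_{L^2}(1)$, where $\mathcal W$ is unitary (a rescaled Hankel transform). Hence there is $u^*$ with $\eps(t)-e^{-itH}u^*\to0$. By \eqref{slow},
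\[
\nrm{S(t)}_{L^2(r\ge\eta\sqrt t)}\le\nrm{S(t')}_{L^2(r\ge\eta\sqrt t)}+C\eta^{-1}\Big(\int_{t'}^\infty k\Big)^{1/2}.
\]
We let $t\to\infty$ and then $t'\to\infty$.

In both cases we obtain, for every fixed $\eta\in(0,\infty)$,
\[
\nrm{\eps+S^*-\ur}_2+\nrm{S-S^*}_{L^2(r\ge\eta\omega)}+\nrm{\,|\eps|+|S^*|+|\ur|\,}_{L^2(r\le\eta\omega)}\to0 .
\]
Thus the $L^2$ norm of $S(t)$ on any region $r\sim\omega(t)$ tends to zero. Conservation of the charges also gives
\begin{equation}\label{charge}
\sigma[S(t)](\eta\omega(t))\to\sigma(u_0)-\sigma(u^*),
\end{equation}
locally uniformly in $\eta\in(0,\infty)$.

Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,\frac14]$ and supported in $[0,\frac13]$, and put $f=\chi(r/\omega)S$. The first three terms in Proposition \ref{p:asy} then tend to zero. Moreover $b(f)=\chi(r/\omega)\,b(S)+o_{L^2}(1)$. It remains to prove that
\begin{equation}\label{bsmall}
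\nrm{b(S(t))}_{L^2(r\le\omega(t)/3)}\to0 .
\end{equation}

\emph{Step 2: proof of \eqref{bsmall}.} The intervals $V_\ell$ with $e^{\ell+1}\le\omega(t)$ cover the region in \eqref{bsmall}. For such $\ell$, let $J_\ell=[t-e^{2\ell},t]\subset[t-\frac12\omega(t)^2,t]$. For $t'\in J_\ell$ we have, on $V_\ell$,
\[
|a[S(t)]-a[S(t')]|\les\big|\sigma[S(t)]-\sigma[S(t')]\big|(\omega(t))+\nrm{S(t)-S(t')}_{L^2(r\ge e^{\ell-1})}=o(1).
\]
By \eqref{charge} and \eqref{slow}, this holds uniformly in $\ell$ and $t'$. Consequently
\[
\nrm{r\,b(S(t))}_{L^2(V_\ell)}\les\nrm{r\,b(S(t'))}_{L^2(V_\ell)}+\int_{J_\ell}\nrm{r\rd_tS}_{H^1(V_\ell)}+o(1)\nrm{rS(t)}_{L^2(V_\ell)} .
\]
Square this and average over $t'\in J_\ell$. Since $r^2\sim|J_\ell|$ on $V_\ell$,
\[
\nrm{r\,b(S(t))}_{L^2(V_\ell)}^2\les\int_{J_\ell}\Big(\nrm{b(S)}_{L^2(V_\ell)}^2+\nrm{r^2\rd_tS}_{H^1(V_\ell)}^2\Big)dt'+o(1)\nrm{rS(t)}_{L^2(V_\ell)}^2 .
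\]
The sum over $\ell$ is at most $C\int_{t-\omega^2/2}^tk+o(1)$, which tends to zero. \qed

\subsection{Proof of Proposition \ref{p:tower}}
Let $v_n=rf_n$. Then $\rd_sv_n-(a[f_n]+1)v_n\to0$ in $\sH^0$, and so $v_n$ is bounded in $\sH^1$.

\emph{Step 1: parametrization by charge.} Put $y_n(s)=\sum_j\sigma_j[f_n](e^s)$. We can write $\sigma[f_n]=\Sigma_n(y_n)$, where the components of $\Sigma_n$ are nondecreasing and sum to $y$ on $[0,y_n(\infty)]$. In particular they are $1$-Lipschitz. Extend them by constants. Along a subsequence, $y_n(\infty)\to\bar y$ and $\Sigma_n\to\Sigma$ uniformly.

Integrating $\rd_s|v_{n,j}|^2$ from $-\infty$ gives, uniformly in $s$,
\begin{equation}\label{q}
|v_{n,j}(s)|^2=q_j(y_n(s))+o(1),\qquad q_j(y)=4\int_0^y(m+1-K\Sigma)_j\,d\Sigma_j .
\end{equation}
Hence $q_j\ge0$ on $[0,\bar y]$, and $q_j(0)=q_j(\bar y)=0$. Since $K$ is symmetric, we get the Pohozaev identity
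\[
q:=\sum_jq_j=4(m+1)\cdot\Sigma-2\,\Sigma\cdot K\Sigma .
\]

\emph{Step 2: $q$ has finitely many zeros in $[0,\bar y]$.} Let $q(y_0)=0$, and put $\alpha=m+1-K\Sigma(y_0)$. Suppose that $y_1\neq y_0$ is another zero, so close to $y_0$ that $(m+1-K\Sigma)_j$ has a strict sign between them whenever $\alpha_j\ne0$. Put $\xi=\Sigma(y_1)-\Sigma(y_0)$.

Every $q_j$ vanishes at both points, so $\xi_j=0$ whenever $\alpha_j\ne0$. Therefore
\[
0=q(y_1)-q(y_0)=4\alpha\cdot\xi-2\xi\cdot K\xi=-2\xi\cdot K\xi .
\]
One of $\pm\xi$ is a nonzero vector with nonnegative entries, which contradicts \eqref{cop}. Thus the zeros are isolated. We list them as $0=y^0<\dots<y^L=\bar y$.

\emph{Step 3: the vortices.} For $1\le l\le L$, choose $s_{l,n}$ with $y_n(s_{l,n})=\frac12(y^{l-1}+y^l)$. Along a subsequence, $v_n(\cdot+s_{l,n})$ converges to some $z^l$, weakly in $\sH^1$ and locally uniformly. By \eqref{q}, the limit $y(s)$ of $y_n(s+s_{l,n})$ solves
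\[
\rd_sy=\tfrac12|z^l|^2=\tfrac12q(y).
\]
Since $q$ is Lipschitz, $y(s)$ stays in $(y^{l-1},y^l)$ and tends to the endpoints as $s\to\mp\infty$. It follows that $s_{l+1,n}-s_{l,n}\to\infty$.

Passing to the limit in the equation for $v_n$, we see that $Q^l=z^l/r$ is a vortex of index $m-K\Sigma(y^{l-1})$, with $\sigma(Q^l)=\Sigma(y^l)-\Sigma(y^{l-1})$. So the $Q^l$ form a tower, and \eqref{poh} is the identity $q(\bar y)=0$. With $\lambda_{l,n}=e^{s_{l,n}}$, weak convergence and the separation of scales give
\[
\Big\Vert f_n-\sum_lQ^l_{\lambda_{l,n}}\Big\Vert_2^2=\nrm{f_n}_2^2-\sum_l\nrm{Q^l}_2^2+o(1)=2\bar y-2\sum_l(y^l-y^{l-1})+o(1)=o(1).
\]
This proves the proposition. \qed

\subsection{Proof of Corollary \ref{cor}}
(a) A vortex of index $p$ has constant phase, and $\sigma=\sigma[Q]$ solves $\rd_s\sigma=2(p+1)\sigma-\sigma^2$. Hence $p>-1$ and $\sigma(Q)=2(p+1)$. The next index in a tower would be $-p-2<-1$. So $L\le1$, and $L=1$ requires $m\ge0$. In that case, solving the ODE shows that the vortex is $e^{i\gamma}Q_\lambda$ with $Q$ as stated.

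If $u$ does not scatter, then $L=1$ along every sequence. Theorem \ref{main} therefore gives
\[
\inf_{\lambda,\gamma}\Big(\nrm{u(t)-\ur(t)-e^{i\gamma}Q_\lambda}_2+\lambda/\omega(t)\Big)\to0\quad\text{as }t\to T .
\]

(b) Let $Q$ be a vortex of index $p\in\Z^N$, and put $\sigma_0=\sigma_{N+1}=0$. Choose integers $\mu_1^0,\dots,\mu^0_{N+1}$ with $\mu^0_j-\mu^0_{j+1}=p_j+1$. Set $\mu_j=\mu_j^0+\frac12(\sigma_{j-1}-\sigma_j)$ and $c_j=r|Q_j|/\sqrt8$. Then
\[
\rd_sc_j=(\mu_j-\mu_{j+1})c_j,\qquad\rd_s\mu_j=2(c_{j-1}^2-c_j^2),\qquad c_0=c_{N+1}=0 .
\]
These are Flaschka's equations \cite{F}, which preserve the spectrum of the Jacobi matrix with diagonal $\mu$ and off-diagonal $c$. Since $c\to0$ as $s\to\pm\infty$, the vector $\mu(+\infty)$ is a permutation of $\mu^0$. Hence $\sigma(Q)\in2\Z^N$, and the next index $p-K\sigma(Q)$ lies in $\Z^N$. By induction along the tower, $\sigma^*\in2\Z^N$. \qed

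\end{document}
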